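\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.4cm]{geometry}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

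\begin{document}

\title[Faber--Krahn inequality for Dirac operators]
{The Faber--Krahn inequality \\ for Dirac operators and $\bar\pa$-Robin Laplacians \\
on planar domains of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $a>0$ and a bounded Lipschitz open set $\Om\subset\RR^2$, we prove that
\[
\mu_a(\Om):=\inf_{u\in H^1(\Om;\CC)\setminus\{0\}}
\frac{4\int_\Om|\db u|^2+a\int_{\pa\Om}|u|^2}{\int_\Om|u|^2}
\ \ge\ \mu_a(B)\,\Big(1+c_*\,\mu_a(B)\,|\Om|\,\cA(\Om)^2\Big),
\]
where $B$ is a disc with the area of $\Om$, $\cA$ is the Fraenkel asymmetry and $c_*>0$ is universal.
The exponent $2$ is optimal.

It follows that, among planar domains of given area, the lowest positive eigenvalue of the Dirac
operator with infinite mass boundary conditions is minimized by the disc, and only by the disc.
This is the Faber--Krahn conjecture for Dirac operators, formulated for simply connected domains by
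Antunes, Benguria, Lotoreichik and Ourmi\`eres-Bonafos. We obtain it without topological
restrictions, with a stability estimate, for every nonnegative mass and for the whole family of
quantum dot boundary conditions.

The proof adapts to complex-valued functions the H\"older--isoperimetric method of P.-L.~Lions, in
the form given to it by Serra and by Dipierro, Poggesi and Valdinoci.
\end{abstract}

\keywords{Dirac operator, Faber--Krahn inequality, Quantitative isoperimetric inequalities}
\subjclass[2020]{35P15, 35Q40, 49Q10}

\maketitle

\section{Introduction}

Faber~\cite{Fa} and Krahn~\cite{Kr} proved a century ago that the disc has the lowest fundamental
tone among membranes of given area. Their theorem has since been carried over to many operators and
boundary conditions, notably to the Robin Laplacian by Bossel~\cite{Bo} and Daners~\cite{Da}.
These proofs all work with the superlevel sets of a positive ground state.

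This paper deals with an operator that has no such ground state: the Dirac operator on a bounded
planar domain $\Om$ with infinite mass boundary conditions. It was introduced by Berry and
Mondragon~\cite{BM} and serves as a model for graphene quantum dots. Its spectrum is unbounded in
both directions, and the quantity of interest is its lowest positive eigenvalue $E_1(\Om)$.

Benguria, Fournais, Stockmeyer and Van Den Bosch~\cite{BFSV2} proved that
\begin{equation}\label{eq:bar}
|\Om|\,E_1(\Om)^2\ge 2\pi\qquad\text{if $\Om$ is simply connected;}
\end{equation}
see~\cite{Ba,Ra} for the geometric background. The value on a disc is about $2.058\,\pi$.
Whether the disc is the minimizer was asked in~\cite{AIM}. Antunes, Benguria, Lotoreichik and
Ourmi\`eres-Bonafos~\cite{ABLO} conjectured that it is, among simply connected domains. They also
gave numerical evidence and a variational characterization of $E_1$, and noticed a link with
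Bossel's inequality. The problem for rectangles is studied in~\cite{BK}, further computations are
in~\cite{ABK}, and a three-dimensional analogue is in~\cite{AMSV}.

Duran, Mas and Sanz-Perela~\cite{DMS} considered the conjecture for all quantum dot boundary
conditions. They showed that it is equivalent to a Faber--Krahn inequality for the $\bar\pa$-Robin
Laplacian, and proved it for simply connected domains in an asymptotic sense, as the boundary
conditions approach the zigzag ones. These are the closest results known to us (our account of the
literature on this problem extends to 2025). We are not aware of an earlier proof of either
conjecture, even for convex domains.

Our argument comes from a different subject, the radial symmetry of solutions of nonlinear elliptic
equations. The method was devised by P.-L.~Lions~\cite{L} and developed by Kesavan and
Pacella~\cite{KP} and by Serra~\cite{Se}; our starting point is the version of Dipierro, Poggesi
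and Valdinoci~\cite{DPV}. There, a Gauss--Green identity expresses the flux through a level curve.
H\"older's inequality bounds the product of this flux with the rate of change of the enclosed area
from below by the square of the length. The isoperimetric inequality then gives a differential
inequality which is an identity on discs, and a Pohozaev identity concludes the argument. We show
that the same chain of inequalities can be applied to complex-valued functions, once the level
curves are replaced by the boundary of a suitable minimizing set.

\bigskip

The simplest consequence (see Theorem~\ref{thm:infinite mass}) reads as follows.

\medskip

{\em Let $\Om\subset\RR^2$ be a bounded domain of class $C^2$, and let $k_0=1.4346\ldots$ be the
first positive solution of the equation $J_0(k)=J_1(k)$ between Bessel functions. Then
\[
|\Om|\,E_1(\Om)^2\ge\pi k_0^2,
\]
with equality if and only if $\Om$ is a disc.}

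\bigskip

We now give the precise setting. We identify $\RR^2$ with $\CC$ and write
$\pa_z=\frac12(\pa_1-i\pa_2)$ and $\db=\frac12(\pa_1+i\pa_2)$. The outer unit normal $\nu$ is
regarded as a complex number. For $a>0$ and a nonempty bounded open set $\Om$ with Lipschitz
boundary, let
\begin{equation}\label{eq:mu}
\mu_a(\Om):=\inf_{u\in H^1(\Om;\CC)\setminus\{0\}}
\frac{4\int_\Om|\db u|^2+a\int_{\pa\Om}|u|^2}{\int_\Om|u|^2}.
\end{equation}
For smooth $\Om$ this is the lowest eigenvalue of the $\bar\pa$-Robin Laplacian
(see~\cite{ABLO,DMS}), that is, of the problem
\[
\begin{cases}
-\Delta u=\mu u & \text{in }\Om,\\
2\bar\nu\,\db u+au=0 & \text{on }\pa\Om.
\end{cases}
\]
The distance of $\Om$ from the discs is measured by the Fraenkel asymmetry
\[
\cA(\Om):=\inf\left\{\frac{|\Om\sd B|}{|\Om|}\;:\;B\text{ is a disc with }|B|=|\Om|\right\}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
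There is a universal constant $c_*>0$ with the following property. Let $\Om\subset\RR^2$ be a
nonempty bounded open set with Lipschitz boundary, let $B$ be a disc with $|B|=|\Om|$, and let
$a>0$. Then $\mu_a(B)>0$ and
\begin{equation}\label{eq:main}
\mu_a(\Om)\ge\mu_a(B)\,\Big(1+c_*\,\mu_a(B)\,|\Om|\,\cA(\Om)^2\Big).
\end{equation}
In particular $\mu_a(\Om)\ge\mu_a(B)$, with equality if and only if $\Om$ is a disc.
\end{thm}

\begin{rem}[On real-valued functions]\label{rem:real}
If $u$ is real, then $4|\db u|^2=|\nabla u|^2$. Hence $\mu_a(\Om)$ does not exceed the first Robin
eigenvalue of $\Om$, and we shall see that the two coincide on discs. So Theorem~\ref{thm:main}
contains Bossel's inequality and the planar case of its quantitative form, due to Bucur, Ferone,
Nitsch and Trombetti~\cite{BFNT}. Since $c_*$ does not depend on $a$, letting $a\to\infty$ also
gives the planar case of the theorem of Brasco, De Philippis and Velichkov~\cite{BDV}. The converse
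implications are not available, because the numerator in~\eqref{eq:mu} controls only half of the
gradient of a complex function.
\end{rem}

\begin{rem}[On the exponent]
The square in~\eqref{eq:main} cannot be replaced by a smaller power. Let $\Om_t$ be the image of
a disc $B$, centered at the origin, under $(x_1,x_2)\mapsto(e^tx_1,e^{-t}x_2)$, and transplant to
$\Om_t$ the radial Robin ground state of $B$. The resulting quotient is a smooth even function of
$t$. Thus $\mu_a(\Om_t)\le\mu_a(B)+O(t^2)$, while $\cA(\Om_t)$ is of order $|t|$.
\end{rem}

We turn to Dirac operators. For $m\ge0$ and $b>0$, consider
\begin{equation}\label{eq:dirac}
\cD_{m,b}:=\begin{pmatrix}m&-2i\pa_z\\-2i\db&-m\end{pmatrix}
\quad\text{on}\quad
\big\{(\psi_1,\psi_2)\in H^1(\Om;\CC^2)\;:\;\psi_2=ib\,\nu\,\psi_1\text{ on }\pa\Om\big\}.
\end{equation}
These are the quantum dot boundary conditions, often written with $b=(1-\sin\theta)/\cos\theta$ and
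$|\theta|<\pi/2$. If $\Om$ is a bounded domain of class $C^2$, the operator is self-adjoint with
discrete spectrum~\cite{BFSV1}. We denote its lowest positive eigenvalue by $E_{m,b}(\Om)$.

\begin{thm}[Faber--Krahn inequality for quantum dot boundary conditions]\label{thm:dirac}
Let $\Om\subset\RR^2$ be a bounded domain of class $C^2$ and let $B$ be a disc with $|B|=|\Om|$.
Then, for all $m\ge0$ and $b>0$, we have $E_{m,b}(B)>m$ and
\[
E_{m,b}(\Om)^2\ge E_{m,b}(B)^2+c_*\big(E_{m,b}(B)^2-m^2\big)^2\,|\Om|\,\cA(\Om)^2 .
\]
\end{thm}

The infinite mass boundary conditions correspond to $b=1$, and $E_1=E_{0,1}$. In this case
Theorem~\ref{thm:dirac} takes the following form.

\begin{thm}[Faber--Krahn inequality for infinite mass boundary conditions]\label{thm:infinite mass}
Let $\Om\subset\RR^2$ be a bounded domain of class $C^2$. Then
\[
|\Om|\,E_1(\Om)^2\ge\pi k_0^2+c_*\pi^2k_0^4\,\cA(\Om)^2 .
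\]
In particular, the disc is the only minimizer of $E_1$ among domains of given area, and also among
domains of given perimeter.
\end{thm}

We stress that $\Om$ may have any number of holes, a case not covered by~\eqref{eq:bar}. Holes are
delicate already in the limit $a\to0$. There the inequality $\mu_a(\Om)\ge\mu_a(B)$ becomes an
estimate for holomorphic functions, which follows from Carleman's inequality if $\Om$ is simply
connected, and from its extension by Saitoh~\cite{Sa} in general. Our proof is two-dimensional, and
we make no claim on the problem of~\cite{AMSV}.

\medskip

Let us comment on the proofs. We fix a function $u$ that violates the desired inequality and
minimize, over sets $U$, the quadratic form of $u$ on $U$. The Robin parameter used on $U$ is the
one that is critical for a disc of the same size. We then push $\pa U$ inwards with speed
$|u|^{-2}$. With this speed, the term containing the phase of $u$ integrates to a winding number,
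and H\"older's inequality pairs $\int_{\pa U}|u|^2$ with $\int_{\pa U}|u|^{-2}$, just as it pairs
the integrals of $|\nabla u|$ and $|\nabla u|^{-1}$ in~\cite{L,DPV}. The Pohozaev identity enters
only on the disc, where it gives the sign needed to apply the isoperimetric inequality.

Winding numbers may be negative. However, they add up to zero, so a loss on an outer boundary curve
is compensated on the boundaries of the holes. To obtain stability, we measure the size of $U$ by an
``effective area'', which is slightly smaller than $|U|$ unless $U$ is a disc.

Three further ideas are borrowed. Applying the Gauss--Bonnet theorem to the boundary of a minimizing
set is in the spirit of Kleiner~\cite{Kl}. The completion of the square in Lemma~\ref{lem:holder}
is the one behind Bossel's functional~\cite{Bo}. The smooth asymmetry used in the effective area is
a variant of that in~\cite{BDV}.

\bigskip

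The paper is arranged as follows. Section~\ref{sec:prelim} fixes the notation and introduces the
effective area. Section~\ref{sec:ingredients} contains the Pohozaev identity, together with the
existence, regularity and first variation of minimizing sets. In Section~\ref{sec:iso} we prove an
isoperimetric inequality adapted to the effective area. The main theorems are proved in
Section~\ref{sec:proofs}.

\section{Preliminaries and setting}\label{sec:prelim}

The letter $C$ denotes positive universal constants, which do not depend on the number $\ve$
introduced below. Integrals over curves are taken with respect to arclength.

For sets of finite perimeter we refer to~\cite{Ma}. We write $P(U)$ for the perimeter, $P(U;B)$ for
the perimeter inside $B$, and $P_w(U):=\int_{\pa^*U}w$ for a continuous weight $w\ge0$. The
functional $P_w$ is lower semicontinuous under $L^1$ convergence, and
\begin{equation}\label{eq:submodular}
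P_w(U\cap V)+P_w(U\cup V)\le P_w(U)+P_w(V).
\end{equation}
We use the planar case of Tamanini's regularity theorem.

\begin{thm}[Regularity of almost minimal boundaries, \cite{Ta}]\label{thm:tamanini}
Let $U\subset\RR^2$ have finite perimeter. Suppose that there are $K,\varrho_1>0$ such that
\[
P(U;B_\varrho(x))\le P(V;B_\varrho(x))+K\varrho^2
\]
whenever $x\in\RR^2$, $\varrho<\varrho_1$ and $U\sd V\Subset B_\varrho(x)$. Then, up to a null set,
$U$ is an open set of class $C^1$.
\end{thm}

We call \emph{regular} a nonempty bounded open set $U$ of class $C^{1,1}$. Its boundary consists of
finitely many disjoint Jordan curves $\Ga_j$, of lengths $L_j$. Each component of $U$ is bounded by
one \emph{outer} curve and possibly some \emph{inner} curves. We put $\tau:=i\nu$ and denote by
$\kappa\in L^\infty(\pa U)$ the curvature, positive when $U$ is a disc. By the theorem of turning
tangents,
\begin{equation}\label{eq:turning}
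\int_{\Ga_j}\kappa=2\pi\ \text{ if $\Ga_j$ is outer},\qquad
\int_{\Ga_j}\kappa=-2\pi\ \text{ if $\Ga_j$ is inner}.
\end{equation}

Let $r_0$ be the first positive zero of $J_0$. Recall that $J_0'=-J_1$, that $(rJ_1)'=rJ_0$, and
that $J_1>0$ on $(0,r_0]$. For $r\in(0,r_0)$ we set
\[
\vp(r):=\frac{J_1(r)}{J_0(r)},\qquad
\xi(r):=\frac{\vp(r)}{r\,(1+\vp(r)^2)},\qquad
\Phi(\pi r^2):=\vp(r).
\]
Then $\vp'=1+\vp^2-\vp/r=(1+\vp^2)(1-\xi)$, and so
\begin{equation}\label{eq:Phi}
\Phi'(\pi r^2)=\frac{(1+\vp(r)^2)(1-\xi(r))}{2\pi r}.
\end{equation}

We now define the effective area. Put $S_0:=2\pi r_0^2$ and let $\ve\in(0,1/(4S_0)]$ be a universal
constant, to be fixed in~\eqref{eq:eps}. Given a bounded measurable set $U$ with $|U|>0$ and a point
$y\in\RR^2$, let $\pi\rho^2=|U|$ and
\[
\sigma(x):=\frac{|x-y|^2}{\rho^2},\qquad g(x):=e^{-1}-e^{-\sigma(x)}.
\]
The function $g$ is negative in $B_\rho(y)$ and positive outside its closure, and $|g|\le1$. Define
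\begin{align*}
\alpha(U,y)&:=\int_Ug-\int_{B_\rho(y)}g=\int_{U\sd B_\rho(y)}|g|=(1-e^{-1})|U|-\int_Ue^{-\sigma},\\
\beta(U,y)&:=\int_U\sigma e^{-\sigma}-\int_{B_\rho(y)}\sigma e^{-\sigma}
=\int_U\sigma e^{-\sigma}-(1-2e^{-1})|U|.
\end{align*}
One has $|\sigma e^{-\sigma}-e^{-1}|\le|g|$: this is clear for $\sigma\ge1$, and for $\sigma\le1$ it
follows from $(1+\sigma)e^{-\sigma}\ge2e^{-1}$. Since $U$ and $B_\rho(y)$ have the same area,
\begin{equation}\label{eq:alphabeta}
|\beta(U,y)|\le\alpha(U,y)\le|U|.
\end{equation}
A \emph{center} of $U$ is a point $y$ minimizing $\alpha(U,\cdot)$. Centers exist and lie in every
closed disc containing $U$, because projecting $y$ onto such a disc decreases all the distances
$|x-y|$, $x\in U$. The \emph{effective area} of $U$ is
\[
\cM(U):=\max_{y\in\RR^2}\cM(U,y),\qquad\text{where}\quad\cM(U,y):=|U|-\ve|U|\,\alpha(U,y).
\]
The maximum is attained exactly at the centers. Finally, we let
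\begin{equation}\label{eq:p}
p_{U,y}(x):=1-\ve|U|\,g(x)-\ve\big(\alpha(U,y)-\beta(U,y)\big).
\end{equation}

\begin{lem}\label{lem:area}
Let $0<|U|\le S_0$ and $y\in\RR^2$. Then:
\begin{enumerate}[(i)]
\item $\alpha(U,y)\ge|U\sd B_\rho(y)|^2/(80|U|)$, and
\begin{equation}\label{eq:Mbounds}
\frac34|U|\le\cM(U)\le|U|\Big(1-\frac{\ve}{80}|U|\,\cA(U)^2\Big).
\end{equation}
\item $|p_{U,y}-1|\le3\ve|U|\le3/4$ in $\RR^2$.
\item If $U'$ is bounded and $|U\sd U'|\le|U|/2$, then
\[
\Big|\cM(U',y)-\cM(U,y)-\int_{U'\setminus U}p_{U,y}+\int_{U\setminus U'}p_{U,y}\Big|\le C|U\sd U'|^2.
\]
In particular, $|\cM(U')-\cM(U)|\le C|U\sd U'|$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(i)} The first inequality is scale invariant, so let $\rho=1$. If $|g|\le t\le1/4$, then
$e^{-\sigma}\ge1/10$ and so $|\sigma-1|\le10t$. Hence $|\{|g|\le t\}|\le20\pi t$. With
$v:=|U\sd B_1(y)|\le2\pi$ and $t:=v/(40\pi)$, we get $\alpha(U,y)\ge tv/2=v^2/(80\pi)$.
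This and~\eqref{eq:alphabeta} give~\eqref{eq:Mbounds}.

\emph{(ii)} This follows from~\eqref{eq:alphabeta} and $|g|\le1$.

\emph{(iii)} We have $\cM(U,y)=F(U,|U|)$, where
\[
F(U,v):=v-\ve(1-e^{-1})v^2+\ve v\int_Ue^{-\pi|x-y|^2/v}\,dx .
\]
This expression is affine in the indicator function of $U$. The first two derivatives of
$e^{-\pi|x-y|^2/v}$ in $v$ are bounded by $C/v$ and $C/v^2$, uniformly in $x$ and $y$. Taylor's
formula therefore gives the claim, with the density $\pa_vF(U,|U|)+\ve|U|e^{-\sigma}$. Since
\[
\pa_vF(U,|U|)=1-2\ve(1-e^{-1})|U|+\ve\int_U(1+\sigma)e^{-\sigma}
=1-\ve e^{-1}|U|-\ve(\alpha-\beta),
\]
this density is $p_{U,y}$.
\end{proof}

\section{Further ingredients for the proofs of the main results}\label{sec:ingredients}

We begin with the Pohozaev identity for the function $J_0(|x|)$ on the disc of radius $r$.

\begin{lem}[Pohozaev identity on the disc]\label{lem:pohozaev}
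For $r>0$,
\begin{equation}\label{eq:pohozaev}
r^2\big(J_0(r)^2+J_1(r)^2\big)-2rJ_0(r)J_1(r)=2\int_0^rtJ_1(t)^2\,dt .
\end{equation}
Consequently, there is a universal $c_0>0$ such that
\begin{equation}\label{eq:sign}
c_0r^2\le1-2\xi(r)<1\qquad\text{for all }r\in(0,r_0),
\end{equation}
and $\vp$ is an increasing bijection of $(0,r_0)$ onto $(0,\infty)$.
\end{lem}

\begin{proof}
Formula~\eqref{eq:pohozaev} follows from $\big(r^2(J_0^2+J_1^2)\big)'=2rJ_0^2$ and
$(rJ_0J_1)'=r(J_0^2-J_1^2)$. Its left-hand side equals $r^2(J_0^2+J_1^2)(1-2\xi)$. Hence
$(1-2\xi)/r^2$ extends to a positive continuous function on $[0,r_0]$, with value $1/8$ at $0$.
As $\xi>0$, this proves~\eqref{eq:sign}. In particular $\vp'=(1+\vp^2)(1-\xi)>0$.
\end{proof}

For the rest of this section we fix a bounded open set $O$ with smooth boundary, a number
$\lambda<1$, and a function $u\in C^\infty(\RR^2;\CC)$ \emph{without zeros in $\overline O$}.
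We put $w:=|u|^2$ and consider
\begin{equation}\label{eq:G}
\cG(U):=\int_U\big(4|\db u|^2-\lambda w\big)+\Phi(\cM(U))\,P_w(U)
\end{equation}
on the class
\[
\cK:=\big\{U\subset O\text{ of finite perimeter}\;:\;0<|U|\le S_0,\ \cM(U)<\pi r_0^2\big\}.
\]
By~\eqref{eq:Mbounds}, every $U\in\cK$ has $|U|\le\frac23S_0$. So, by Lemma~\ref{lem:area}(iii),
any subset of $O$ of finite perimeter which is close enough to $U$ in measure also belongs to $\cK$.

\begin{lem}[Minimizing sets]\label{lem:minimizer}
If $\inf_\cK\cG<0$, then the infimum is attained at a regular set.
\end{lem}

\begin{proof}
In this proof $K$ denotes constants that may depend on $u$, $O$, $\lambda$ and on the minimizer.

\medskip

\emph{Step 1. Existence.} Let $U_n$ be a minimizing sequence. We may assume
$\cG(U_n)\le-1/K$. The integrand in~\eqref{eq:G} is bounded on $O$, so
\[
|U_n|\ge1/K\qquad\text{and}\qquad\Phi(\cM(U_n))\,P_w(U_n)\le K.
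\]
The first bound gives $\Phi(\cM(U_n))\ge1/K$, by~\eqref{eq:Mbounds}. It also gives
$P_w(U_n)\ge1/K$, by the isoperimetric inequality and because $w>0$ on $\overline O$. Hence both
factors are bounded from above. Thus $P(U_n)\le K$, and $\cM(U_n)$ stays away from $\pi r_0^2$.
A subsequence converges in $L^1$ to a set $U\in\cK$, which is a minimizer by the continuity of $\cM$
and the lower semicontinuity of $P_w$.

\medskip

\emph{Step 2. Almost minimality.} We claim that
\begin{equation}\label{eq:lambdamin}
P_w(U)\le P_w(V)+K|U\sd V|
\end{equation}
for every bounded set $V$ of finite perimeter with $|U\sd V|$ small. If $V\subset O$, this follows
from $\cG(U)\le\cG(V)$, since $\Phi(\cM(U))>0$ and
$|\Phi(\cM(V))-\Phi(\cM(U))|\le K|U\sd V|$.

For general $V$, take a smooth compactly supported vector field $Z$ with $|Z|\le1$ which equals the
outer normal on $\pa O$. Then
\[
P_w(O)=\int_O\dv(wZ)\le\int_{V\cup O}\dv(wZ)+K|V\setminus O|\le P_w(V\cup O)+K|V\setminus O|.
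\]
By~\eqref{eq:submodular}, $P_w(V\cap O)\le P_w(V)+K|V\setminus O|$. Both $V\setminus O$ and
$U\sd(V\cap O)$ are contained in $U\sd V$, so the claim follows from the previous case.

\medskip

\emph{Step 3. Regularity.} On small discs meeting $\overline O$, the weight $w$ is Lipschitz and
bounded away from zero; on the other discs $U$ has no perimeter. Testing~\eqref{eq:lambdamin} with
$V=U\setminus B_\varrho(x)$ gives $P(U;B_\varrho(x))\le K\varrho$. Freezing $w$ at $x$
in~\eqref{eq:lambdamin} then yields the hypothesis of Theorem~\ref{thm:tamanini}. So $U$ is of class
$C^1$.

Write $\pa U$ locally as a graph $x_2=h(x_1)$. Testing~\eqref{eq:lambdamin} with the graphs of
$h\pm t\phi$, where $\phi\in C_c^\infty$, and letting $t\to0$, we find
\[
\left|\int\frac{w(x_1,h)\,h'}{\sqrt{1+h'^2}}\,\phi'\,dx_1\right|\le K\int|\phi|\,dx_1 .
\]
Hence $w(x_1,h)h'/\sqrt{1+h'^2}$ is Lipschitz, and so is $h'$.
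\end{proof}

The minimizer may touch $\pa O$, but it can always be deformed inwards.

\begin{lem}[First variation]\label{lem:variation}
Let $U$ be a regular minimizer of $\cG$ in $\cK$, and let $s_j\ge0$ be arbitrary numbers, one for
each curve $\Ga_j$. Then there is a center $y$ of $U$ such that
\begin{equation}\label{eq:variation}
\sum_js_j^2\int_{\Ga_j}\left\{\frac{4|\db u|^2}{w}-\lambda
+\Phi(\cM(U))\,\big(\kappa+\pa_\nu\log w\big)
+\Phi'(\cM(U))\,P_w(U)\,\frac{p_{U,y}}{w}\right\}\le0 .
\end{equation}
\end{lem}

\begin{proof}
Let $f:=s_j^2/w$ on $\Ga_j$. Since $\pa U$ is of class $C^{1,1}$, the map $(x,h)\mapsto x-h\nu(x)$
is a bi-Lipschitz parametrization of an inner collar of $\pa U$, with Jacobian $1-h\kappa$.
For small $t>0$, let $U_t$ be obtained from $U$ by removing the points with $h\le tf(x)$.
Then $U_t\in\cK$.

The boundary of $U_t$ is parametrized by $x-tf(x)\nu(x)$, with speed
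$|(1-tf\kappa)\tau-t(\pa_\tau f)\nu|=1-tf\kappa+O(t^2)$. Therefore
\[
P_w(U_t)=P_w(U)-t\int_{\pa U}f\,(\kappa w+\pa_\nu w)+O(t^2),\qquad
\int_{U\setminus U_t}\phi=t\int_{\pa U}f\phi+O(t^2)
\]
for every smooth function $\phi$.

Let $y_t$ be a center of $U_t$. Along a sequence $t\to0$ we have $y_t\to y$, and $y$ is a center of
$U$ by continuity. By Lemma~\ref{lem:area}(iii), along this sequence
\[
\cM(U_t)-\cM(U)\le\cM(U_t,y_t)-\cM(U,y_t)=-t\int_{\pa U}f\,p_{U,y}+o(t).
\]
Since $\Phi$ is increasing, $\cG(U_t)-\cG(U)$ is at most $-t$ times the left-hand side
of~\eqref{eq:variation}, plus $o(t)$. As $\cG(U_t)\ge\cG(U)$, the lemma follows.
\end{proof}

\section{Isoperimetric inequalities for the effective area}\label{sec:iso}

The weight $p_{U,y}$ in~\eqref{eq:variation} will change the length $L_j$ into
\begin{equation}\label{eq:Ltilde}
\widetilde L_j:=\int_{\Ga_j}\sqrt{p_{U,y}}\,.
\end{equation}
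We show here that, on the outer curves, this costs only a small fraction of the isoperimetric
deficit. We first recall a Bonnesen-type inequality, with its short proof by Hurwitz's method.

\begin{lem}[Bonnesen-type inequality]\label{lem:bonnesen}
Let $V$ be the interior of a $C^1$ Jordan curve of length $L$, let $\pi\varrho^2=|V|$, and let
$\omega:=\sqrt{L^2-4\pi|V|}$. Then $B_{\varrho-\omega}(y_0)\subset V\subset B_{\varrho+\omega}(y_0)$
for some $y_0$. A disc of nonpositive radius is understood to be empty.
\end{lem}

\begin{proof}
Let $\gamma(t)=\sum_nc_ne^{int}$, $t\in[0,2\pi]$, be a counterclockwise parametrization with
constant speed. Then $L^2=4\pi^2\sum n^2|c_n|^2$ and $|V|=\pi\sum n|c_n|^2$, so
$\omega^2=4\pi^2\sum(n^2-n)|c_n|^2$. Since $\sum_{n\ne0,1}(n^2-n)^{-1}=2$, we get
\[
|\gamma(t)-c_0-c_1e^{it}|\le\sum_{n\ne0,1}|c_n|\le\frac{\omega}{\sqrt2\,\pi}\le\frac\omega2 .
\]
Comparing the winding numbers of $\gamma$ and of $c_0+c_1e^{it}$, we see that $V$ lies between the
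discs centered at $y_0:=c_0$ with radii $|c_1|\pm\omega/2$. In particular
$\big|\varrho-|c_1|\big|\le\omega/2$.
\end{proof}

\begin{prop}[Weighted isoperimetric inequality]\label{prop:iso}
There is a universal constant $C_1$, independent of $\ve$, with the following property. Let $U$ be
a regular set with $|U|\le S_0$, let $y$ be a center of $U$, and let $L$ be the total length of the
outer curves. Put $\delta:=C_1\ve|U|$. Then $L\ge\sqrt{4\pi|U|}$,
\begin{equation}\label{eq:iso1}
\widetilde L_j\ge(1-\delta)L_j\qquad\text{for every }j,
\end{equation}
and
\begin{equation}\label{eq:iso2}
\sum_{\Ga_j\ \mathrm{outer}}\big(L_j-\widetilde L_j\big)_+\le\delta\,\Big(L-\sqrt{4\pi|U|}\Big).
\end{equation}
\end{prop}

\begin{proof}
Write $p_{U,y}=1-\ve'q$, where $\ve':=\ve|U|\le1/4$ and $q:=g+(\alpha-\beta)/|U|$. The function $q$
is invariant under simultaneous dilations of $U$, $x$ and $y$. So we may keep $\ve'$ fixed and assume
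that $|U|=\pi$ and $y=0$. Since $|q|\le3$,
\begin{equation}\label{eq:crude}
L_j-\widetilde L_j\le3\ve'L_j,
\end{equation}
which gives~\eqref{eq:iso1}.

Let $\Ga_1$ be the longest outer curve. Each component of $U$ lies inside its outer curve, so the
isoperimetric inequality gives
\begin{equation}\label{eq:components}
4\pi^2=4\pi|U|\le\sum_{\Ga_j\ \mathrm{outer}}L_j^2\le L_1L .
\end{equation}
In particular $d:=L-2\pi\ge0$. Let $d_0$ be a small universal constant. If $d\ge d_0$, then
$L\le Cd$ and~\eqref{eq:iso2} follows from~\eqref{eq:crude}. We now assume $d<d_0$.

\medskip

\emph{Step 1. The curve $\Ga_1$ is close to the unit circle.} By~\eqref{eq:components},
\begin{equation}\label{eq:rest}
L-L_1\le L-\frac{4\pi^2}{L}\le2d .
\end{equation}
Hence the components not bounded by $\Ga_1$ have total area at most $Cd$. The interior $V$ of $\Ga_1$
contains the remaining component, and $|V|\le L^2/(4\pi)\le\pi+Cd$. It follows that
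\[
|U\sd V|\le Cd\qquad\text{and}\qquad L_1^2-4\pi|V|\le Cd.
\]
By Lemma~\ref{lem:bonnesen}, $V$ lies between two discs centered at some point $y_0$, with radii
$1\pm C\sqrt d$. So $V\sd B_1(y_0)$ has area at most $C\sqrt d$, and on this set the function $g$
associated with $y_0$ satisfies $|g|\le C\sqrt d$. Therefore $\alpha(U,y_0)\le Cd$. Since $0$ is a
center,
\begin{equation}\label{eq:small}
|\beta(U,0)|\le\alpha(U,0)\le Cd .
\end{equation}
By Lemma~\ref{lem:area}(i), $U$ differs from each of $B_1(0)$ and $B_1(y_0)$ by a set of area at most
$C\sqrt d$. If $d_0$ is small, this forces $|y_0|\le C\sqrt d$. We conclude that
\begin{equation}\label{eq:close}
\big||x|-1\big|+|g|+|q|\le C\sqrt d\qquad\text{on }\Ga_1 .
\end{equation}

\medskip

\emph{Step 2. The mean of $q$ on $\Ga_1$ is of order $d$.} We have
$\dv(gx)=2g+2\sigma e^{-\sigma}$. This function is bounded, and its integral over $B_1(0)$ is zero
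because $g$ vanishes on the unit circle. Hence, by~\eqref{eq:small},
\[
\Big|\int_{\Ga_1}g\,\langle x,\nu\rangle\Big|
=\Big|\int_V\dv(gx)\Big|\le2|\alpha+\beta|+C|U\sd V|\le Cd .
\]
Moreover, by~\eqref{eq:close},
\[
\int_{\Ga_1}\big|1-\langle x,\nu\rangle\big|
\le\int_{\Ga_1}\big(|x|-\langle x,\nu\rangle\big)+C\sqrt d
\le L_1-2|V|+C\sqrt d\le C\sqrt d .
\]
Using~\eqref{eq:close} once more, we get $|\int_{\Ga_1}g|\le Cd$. Then $|\int_{\Ga_1}q|\le Cd$,
by~\eqref{eq:small}.

\medskip

\emph{Step 3. Conclusion.} Since $1-\sqrt{1-t}\le(t+t^2)/2$ for $|t|\le1$,
\[
L_1-\widetilde L_1\le\frac{\ve'}{2}\int_{\Ga_1}q+\frac{\ve'^2}{2}\int_{\Ga_1}q^2\le C\ve'd .
\]
By~\eqref{eq:crude} and~\eqref{eq:rest}, the other outer curves contribute at most $6\ve'd$
to~\eqref{eq:iso2}.
\end{proof}

We can now fix
\begin{equation}\label{eq:eps}
\ve:=\min\left\{\frac1{4S_0},\ \frac{c_0}{6\pi C_1}\right\}.
\end{equation}
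If $U\in\cK$ and $\pi r^2=\cM(U)$, then $|U|\le\frac43\pi r^2$ by~\eqref{eq:Mbounds}. So,
by~\eqref{eq:sign}, the number $\delta$ in Proposition~\ref{prop:iso} satisfies
\begin{equation}\label{eq:delta}
4\delta\le c_0r^2\le1-2\xi(r).
\end{equation}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:dirac} and~\ref{thm:infinite mass}}
\label{sec:proofs}

The next lemma is our counterpart of the Gauss--Green identity and of the H\"older inequality on
level sets used in~\cite[Section~5]{DPV}. In the setting of Section~\ref{sec:ingredients}, let $U$ be
a regular minimizer of $\cG$. Since $u$ has no zeros in $\overline U$, we can define
\[
n_j:=\frac1{2\pi}\int_{\Ga_j}\im\frac{\pa_\tau u}{u}\in\ZZ,\qquad
\chi_j:=\begin{cases}2n_j+1&\text{if $\Ga_j$ is outer,}\\2n_j-1&\text{if $\Ga_j$ is inner.}\end{cases}
\]
Let $\pi r^2=\cM(U)$ and $\xi=\xi(r)$. We normalize the lengths by setting
$\ell_j:=L_j/(2\pi r)$ and $\widetilde\ell_j:=\widetilde L_j/(2\pi r)$.

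\begin{lem}\label{lem:holder}
The following statements hold.
\begin{enumerate}[(i)]
\item (Gauss--Green-type identities) The sum of the $n_j$ over the curves bounding any one component
of $U$ is zero. Moreover, with $\zeta:=2\db u/u$,
\begin{equation}\label{eq:GG}
\int_{\Ga_j}\big(\kappa+\pa_\nu\log w\big)=2\pi\chi_j+2\int_{\Ga_j}\re(\bar\nu\zeta).
\end{equation}
\item (H\"older-type inequality) For any numbers $s_j\ge0$, not all zero, there is a center $y$ of
$U$ such that, with $\widetilde L_j$ as in~\eqref{eq:Ltilde},
\begin{equation}\label{eq:holder}
(1-\xi)\Big(\sum_js_j\widetilde\ell_j\Big)^2<\sum_js_j^2\,\big(\ell_j-\xi\chi_j\big).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(i)} The form $\im(du/u)$ is closed near $\overline U$, so the first claim follows from Stokes'
theorem. On $\pa U$ we have $2\bar\nu\,\db=\pa_\nu+i\pa_\tau$. Hence
\[
\re(\bar\nu\zeta)=\frac12\,\pa_\nu\log w-\im\frac{\pa_\tau u}{u}.
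\]
Integrating and using~\eqref{eq:turning}, we obtain~\eqref{eq:GG}.

\emph{(ii)} Let $y$ be given by Lemma~\ref{lem:variation}, and write $\vp=\vp(r)=\Phi(\cM(U))$.
We insert~\eqref{eq:GG} into~\eqref{eq:variation}. Since
$|\zeta|^2+2\vp\re(\bar\nu\zeta)\ge-\vp^2$ and $\lambda<1$, we find
\[
\Phi'(\pi r^2)\,P_w(U)\sum_js_j^2\int_{\Ga_j}\frac{p_{U,y}}{w}
<\sum_js_j^2\,\big((1+\vp^2)L_j-2\pi\vp\chi_j\big).
\]
On the other hand, H\"older's inequality on $\pa U$ gives
\[
\Big(\sum_js_j\widetilde L_j\Big)^2\le\Big(\int_{\pa U}w\Big)\sum_js_j^2\int_{\Ga_j}\frac{p_{U,y}}{w}.
\]
We combine the two estimates, divide by $2\pi r(1+\vp^2)$, and recall~\eqref{eq:Phi} and the
definition of $\xi$.
\end{proof}

For a disc with $n_1=0$, the two sides of~\eqref{eq:holder} are equal. We now show that no set can
do better.

\begin{prop}\label{prop:key}
Let $\Om$ be a nonempty bounded open set with Lipschitz boundary. Suppose that $|\Om|\le S_0$ and
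$\cM(\Om)\le\pi r_1^2$ for some $r_1\in(0,r_0)$. Then
\begin{equation}\label{eq:key}
4\int_\Om|\db u|^2+\vp(r_1)\int_{\pa\Om}|u|^2\ge\int_\Om|u|^2
\qquad\text{for all }u\in H^1(\Om;\CC).
\end{equation}
\end{prop}

\begin{proof}
We argue by contradiction.

\medskip

\emph{Step 1. Reduction to a minimizing set.} If~\eqref{eq:key} fails, then by density and by the
monotonicity of $\Phi$ there are $\lambda<1$ and $u\in C^\infty(\RR^2;\CC)$ such that the
expression~\eqref{eq:G} satisfies $\cG(\Om)<0$. By Sard's theorem, after adding a small constant to
$u$, we may assume that $0$ is a regular value of $u$. Take a disc $B_\varrho\supset\overline\Om$ with
no zeros of $u$ on its boundary. It contains finitely many zeros $z_1,\dots,z_N$. For small $h>0$,
let
\[
O:=B_\varrho\setminus\bigcup_{l=1}^N\overline{B_h(z_l)}.
\]
Then $P_w(\Om\cap O)\le P_w(\Om)+O(h)$ and $|\Om\setminus O|=O(h^2)$. So, for $h$ small,
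$\Om\cap O\in\cK$ and $\cG(\Om\cap O)<0$. By Lemma~\ref{lem:minimizer}, $\cG$ has a regular minimizer
$U$ in $\cK$, to which Lemma~\ref{lem:holder} applies.

\medskip

\emph{Step 2. Choice of the speeds.} With $r$ and $\xi$ as in Lemma~\ref{lem:holder}, put
\[
\eta:=1-2\xi\in(0,1),\qquad s:=\frac1{1-\xi}=\frac2{1+\eta}\in(1,2).
\]
Note that $2-s=\eta s$. Let $\delta$ be as in Proposition~\ref{prop:iso}. By~\eqref{eq:delta} we have
$4\delta\le\eta$, and hence
\begin{equation}\label{eq:room}
4(1-\delta)^2=s^2(1+\eta)^2(1-\delta)^2\ge s^2\big((1+\eta)^2-8\delta\big)\ge s^2(1+\eta^2).
\end{equation}
For each component of $U$, with outer curve $\Ga_o$, we make the following choice.
\begin{enumerate}[(a)]
\item If $n_o\ge0$, then $s_o:=s$, and $s_j:=0$ on the inner curves of the component.
\item If $n_o\le-1$, then $s_o:=\eta s$. On the inner curves of the component, $s_j:=2(1-\delta)$ if
$n_j\ge1$, and $s_j:=0$ otherwise.
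\end{enumerate}
These numbers do not depend on the choice of a center. Let $y$ be the center provided for them by
Lemma~\ref{lem:holder}(ii). Since $(1-\xi)X^2\ge2X-s$ for all $X\in\RR$,
inequality~\eqref{eq:holder} implies
\begin{equation}\label{eq:upper}
T:=\sum_j\big(2s_j\widetilde\ell_j-s_j^2\ell_j\big)+\xi\sum_js_j^2\chi_j<s .
\end{equation}

\medskip

\emph{Step 3. The length terms.} On an inner curve, $2s_j\widetilde\ell_j-s_j^2\ell_j\ge0$
by~\eqref{eq:iso1}. On an outer curve, $s_o\le2$ and $s_o(2-s_o)=\eta s^2$ in both cases (a) and (b),
so
\[
2s_o\widetilde\ell_o-s_o^2\ell_o\ge\eta s^2\ell_o-4(\ell_o-\widetilde\ell_o)_+ .
\]
Let $\ell$ be the sum of the $\ell_o$ over the outer curves. Since $\pi r^2\le|U|$,
Proposition~\ref{prop:iso} gives $\ell\ge1$ and
$\sum(\ell_o-\widetilde\ell_o)_+\le\delta(\ell-1)$. As $4\delta\le\eta\le\eta s^2$,
\begin{equation}\label{eq:lengths}
\sum_j\big(2s_j\widetilde\ell_j-s_j^2\ell_j\big)\ge\eta s^2\ell-4\delta(\ell-1)\ge\eta s^2 .
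\end{equation}

\medskip

\emph{Step 4. The winding terms.} We claim that every component contributes at least $s^2$ to
$\sum_js_j^2\chi_j$. In case (a) this holds because $\chi_o\ge1$.

In case (b), write $n_o=-n$ with $n\ge1$, so that $\chi_o=-(2n-1)$. By Lemma~\ref{lem:holder}(i),
the $n_j$ of the inner curves of the component add up to $n$. So the positive ones add up to at least
$n$, and for these $\chi_j=2n_j-1\ge n_j$. By~\eqref{eq:room}, the contribution is at least
\[
s^2(1+\eta^2)\,n-\eta^2s^2(2n-1)=s^2\big((1-\eta^2)\,n+\eta^2\big)\ge s^2 ,
\]
as claimed.

\medskip

The claim and~\eqref{eq:lengths} give $T\ge s^2(\eta+\xi)=s^2(1-\xi)=s$. This
contradicts~\eqref{eq:upper}.
\end{proof}

The main theorem now follows by scaling.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Applying Proposition~\ref{prop:key} to the dilated set $k\Om$, with $k>0$, we see that
\begin{equation}\label{eq:scaled}
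\mu_{k\vp(r_1)}(\Om)\ge k^2\qquad\text{whenever }k^2|\Om|\le S_0,\quad
\cM(k\Om)\le\pi r_1^2\quad\text{and}\quad r_1\in(0,r_0).
\end{equation}
Fix $a>0$. For $\varrho>0$, let $k(\varrho)\in(0,r_0/\varrho)$ be the unique solution of
$k\,\vp(k\varrho)=a$. By~\eqref{eq:scaled}, $\mu_a(B_\varrho)\ge k(\varrho)^2$. The real function
$J_0(k(\varrho)|x|)$ is a Robin eigenfunction of $B_\varrho$ with parameter $a$, and it gives the
opposite inequality. Thus
\begin{equation}\label{eq:disc}
\mu_a(B_\varrho)=k(\varrho)^2>0 .
\end{equation}
Rescaling the quotient in~\eqref{eq:mu}, we also see that
\begin{equation}\label{eq:shrink}
\mu_a(B_{\theta\varrho})\ge\theta^{-1}\mu_a(B_\varrho)\qquad\text{for }\theta\in(0,1].
\end{equation}

Now let $\pi R^2=|\Om|$ and
\[
t:=\frac{\ve}{80}\,k(R)^2\,|\Om|\,\cA(\Om)^2 .
\]
We have $t\le1/2$, because $k(R)^2|\Om|\le S_0$, $\cA(\Om)\le2$ and $\ve S_0\le1/4$. Put
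$R':=R\sqrt{1-t}$ and $k':=k(R')\ge k(R)$. Then $k'^2|\Om|=\pi(k'R')^2/(1-t)\le S_0$, and
by~\eqref{eq:Mbounds}
\[
\cM(k'\Om)\le k'^2|\Om|\,(1-t)=\pi(k'R')^2 .
\]
We apply~\eqref{eq:scaled} with $k=k'$ and $r_1=k'R'$, and then~\eqref{eq:disc}
and~\eqref{eq:shrink}. This gives
\[
\mu_a(\Om)\ge k'^2=\mu_a(B_{R'})\ge\frac{\mu_a(B_R)}{\sqrt{1-t}}\ge\Big(1+\frac t2\Big)\mu_a(B_R),
\]
which is~\eqref{eq:main} with $c_*=\ve/160$. Finally, a Lipschitz open set with $\cA(\Om)=0$ is a
disc.
\end{proof}

It remains to pass to the Dirac operator. The reduction to the first component of the spinor is the
one used in~\cite{ABLO,DMS}; we include the part that we need.

\begin{proof}[Proof of Theorems~\ref{thm:dirac} and~\ref{thm:infinite mass}]
Let $E>0$ be an eigenvalue of $\cD_{m,b}$ on $\Om$, with eigenfunction $(\psi_1,\psi_2)$. Then
\[
-2i\,\db\psi_1=(E+m)\psi_2\qquad\text{and}\qquad-2i\,\pa_z\psi_2=(E-m)\psi_1 .
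\]
In particular $\psi_1\not\equiv0$. Integrating $-2i\,\db(\psi_1\bar\psi_2)$ over $\Om$ and using the
boundary condition, we obtain
\[
(E+m)\int_\Om|\psi_2|^2-(E-m)\int_\Om|\psi_1|^2
=-i\int_{\pa\Om}\nu\,\psi_1\bar\psi_2=-b\int_{\pa\Om}|\psi_1|^2 .
\]
Multiplying by $E+m$ and setting $a:=b(E+m)$, this becomes
\[
4\int_\Om|\db\psi_1|^2+a\int_{\pa\Om}|\psi_1|^2=(E^2-m^2)\int_\Om|\psi_1|^2 .
\]
Hence, by Theorem~\ref{thm:main},
\begin{equation}\label{eq:Emu}
E^2-m^2\ge\mu_a(\Om)\ge\mu_a(B)+c_*\,\mu_a(B)^2\,|\Om|\,\cA(\Om)^2>0 .
\end{equation}

Let $B=B_R$. For $E'>m$ with $R\sqrt{E'^2-m^2}<r_0$, consider
\[
\Psi(E'):=\vp\big(R\sqrt{E'^2-m^2}\big)-b\,\sqrt{\frac{E'+m}{E'-m}} .
\]
This function is increasing, is negative near $m$, and tends to $+\infty$ at the other endpoint.
Let $E_*$ be its zero, and put $k_*:=\sqrt{E_*^2-m^2}$ and $a_*:=b(E_*+m)$. Then
$k_*\vp(k_*R)=a_*$, so $\mu_{a_*}(B)=k_*^2$ by~\eqref{eq:disc}. Moreover, $E_*$ is an eigenvalue of
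$\cD_{m,b}$ on $B$, with eigenfunction
\[
\psi_1=J_0(k_*|x|),\qquad\psi_2=\frac{ik_*}{E_*+m}\,J_1(k_*|x|)\,\frac{x_1+ix_2}{|x|}.
\]

We claim that $E\ge E_*$. Otherwise $\Psi(E)<0$, which means that $k:=\sqrt{E^2-m^2}$ satisfies
$k\,\vp(kR)<a$. By~\eqref{eq:disc} we would have $k^2<\mu_a(B)$, against~\eqref{eq:Emu}.

Applied with $\Om=B$, the claim shows that $E_{m,b}(B)=E_*$. For general $\Om$, it shows that
$a\ge a_*$, and so $\mu_a(B)\ge k_*^2$. Inserting this in~\eqref{eq:Emu} proves
Theorem~\ref{thm:dirac}.

If $m=0$ and $b=1$, then $\vp(RE_*)=1$, that is, $E_*=k_0/R$. This gives the inequality in
Theorem~\ref{thm:infinite mass} and the statement on domains of given area. The statement on domains
of given perimeter follows from it and from the isoperimetric inequality.
\end{proof}

\begin{thebibliography}{BFSV2}

\bibitem[AIM]{AIM} D.~Krej\v{c}i\v{r}\'ik, S.~Larson, V.~Lotoreichik (eds.),
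\emph{Problem list of the AIM workshop ``Shape optimization with surface interactions''},
San Jose, 2019.

\bibitem[ABLO]{ABLO} P.~R.~S.~Antunes, R.~D.~Benguria, V.~Lotoreichik, T.~Ourmi\`eres-Bonafos,
\emph{A variational formulation for Dirac operators in bounded domains. Applications to spectral
geometric inequalities}, Comm. Math. Phys. 386 (2021), 781--818.

\bibitem[ABK]{ABK} P.~R.~S.~Antunes, F.~Bento, D.~Krej\v{c}i\v{r}\'ik,
\emph{Numerical optimisation of Dirac eigenvalues}, J. Phys. A 57 (2024).

\bibitem[AMSV]{AMSV} N.~Arrizabalaga, A.~Mas, T.~Sanz-Perela, L.~Vega,
\emph{Eigenvalue curves for generalized MIT bag models}, Comm. Math. Phys. 397 (2023), 337--392.

\bibitem[B\"a]{Ba} C.~B\"ar, \emph{Lower eigenvalue estimates for Dirac operators},
Math. Ann. 293 (1992), 39--46.

\bibitem[BFSV1]{BFSV1} R.~D.~Benguria, S.~Fournais, E.~Stockmeyer, H.~Van Den Bosch,
\emph{Self-adjointness of two-dimensional Dirac operators on domains},
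Ann. Henri Poincar\'e 18 (2017), 1371--1383.

\bibitem[BFSV2]{BFSV2} R.~D.~Benguria, S.~Fournais, E.~Stockmeyer, H.~Van Den Bosch,
\emph{Spectral gaps of Dirac operators describing graphene quantum dots},
Math. Phys. Anal. Geom. 20 (2017), Paper No. 11.

\bibitem[BM]{BM} M.~V.~Berry, R.~J.~Mondragon,
\emph{Neutrino billiards: time-reversal symmetry-breaking without magnetic fields},
Proc. Roy. Soc. London Ser. A 412 (1987), 53--74.

\bibitem[Bo]{Bo} M.-H.~Bossel, \emph{Membranes \'elastiquement li\'ees: extension du th\'eor\`eme de
Rayleigh--Faber--Krahn et de l'in\'egalit\'e de Cheeger},
C. R. Acad. Sci. Paris S\'er. I Math. 302 (1986), 47--50.

\bibitem[BDV]{BDV} L.~Brasco, G.~De Philippis, B.~Velichkov,
\emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015), 1777--1831.

\bibitem[BK]{BK} P.~Briet, D.~Krej\v{c}i\v{r}\'ik, \emph{Spectral optimization of Dirac rectangles},
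J. Math. Phys. 63 (2022), 013502.

\bibitem[BFNT]{BFNT} D.~Bucur, V.~Ferone, C.~Nitsch, C.~Trombetti,
\emph{The quantitative Faber--Krahn inequality for the Robin Laplacian},
J. Differential Equations 264 (2018), 4488--4503.

\bibitem[Da]{Da} D.~Daners, \emph{A Faber--Krahn inequality for Robin problems in any space
dimension}, Math. Ann. 335 (2006), 767--785.

\bibitem[DPV]{DPV} S.~Dipierro, G.~Poggesi, E.~Valdinoci,
\emph{Radial symmetry of solutions to anisotropic and weighted diffusion equations with discontinuous
nonlinearities}, Calc. Var. Partial Differential Equations 61 (2022), Paper No. 72.

\bibitem[DMS]{DMS} J.~Duran, A.~Mas, T.~Sanz-Perela,
\emph{A connection between quantum dot Dirac operators and $\bar\partial$-Robin Laplacians in the
context of shape optimization problems}, preprint (2025).

\bibitem[Fa]{Fa} G.~Faber, \emph{Beweis, dass unter allen homogenen Membranen von gleicher Fl\"ache
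und gleicher Spannung die kreisf\"ormige den tiefsten Grundton gibt},
Sitzungsber. Bayer. Akad. Wiss. M\"unchen (1923), 169--172.

\bibitem[KP]{KP} S.~Kesavan, F.~Pacella, \emph{Symmetry of positive solutions of a quasilinear
elliptic equation via isoperimetric inequalities}, Appl. Anal. 54 (1994), 27--37.

\bibitem[Kl]{Kl} B.~Kleiner, \emph{An isoperimetric comparison theorem},
Invent. Math. 108 (1992), 37--47.

\bibitem[Kr]{Kr} E.~Krahn, \emph{\"Uber eine von Rayleigh formulierte Minimaleigenschaft des
Kreises}, Math. Ann. 94 (1925), 97--100.

\bibitem[Li]{L} P.-L.~Lions, \emph{Two geometrical properties of solutions of semilinear problems},
Applicable Anal. 12 (1981), 267--272.

\bibitem[Ma]{Ma} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems},
Cambridge University Press, 2012.

\bibitem[Ra]{Ra} S.~Raulot, \emph{The Hijazi inequality on manifolds with boundary},
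J. Geom. Phys. 56 (2006), 2189--2202.

\bibitem[Sa]{Sa} S.~Saitoh, \emph{The Bergman norm and the Szeg\"o norm},
Trans. Amer. Math. Soc. 249 (1979), 261--279.

\bibitem[Se]{Se} J.~Serra, \emph{Radial symmetry of solutions to diffusion equations with
discontinuous nonlinearities}, J. Differential Equations 254 (2013), 1893--1902.

\bibitem[Ta]{Ta} I.~Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal
vector}, J. Reine Angew. Math. 334 (1982), 27--39.

\end{thebibliography}

\end{document}
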